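\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\cV{\mathcal{V}}
\newcommand\cR{\mathcal{R}}
\newcommand\one{\mathbf{1}}
\newcommand\va{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Exponential estimates of the Mordell constant for linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\kappa(L)$ denote the supremum of the products $x_1\cdots x_d$ over all
boxes $\prod_i[-x_i,x_i]$ that contain no nonzero point of a unimodular lattice
$L\subset\R^d$. Mordell's inverse problem for Minkowski's theorem on linear
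forms asks for the size of $\kappa_d=\inf_L\kappa(L)$. The best lower bound has
been of order $d^{-d/2}$. We prove that the true decay is exponential:
\[
(0.081\cdots)^d\le\kappa_d\le(0.850\cdots)^{d-1}.
\]
The lower bound comes from the exact solution of another extremal problem. For
every convex body $K$ and every lattice $L$, the infimum of the densities of
coverings by $K$ along the diagonal images of $L$ is at most $d^d/d!$, and this
constant is sharp. The proof rests on a duality formula for an extremal problem
at one point in spaces of trigonometric polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $L\subset\R^d$ be a unimodular lattice, that is, a lattice of covolume $1$.
We write $|K|$ for the volume of a set $K\subset\R^d$, $\#S$ for the cardinality
of a finite set $S$, and $\R_+=[0,\infty)$. Put
\[
E=\{t\in\R^d\colon t_1+\dots+t_d=0\},\qquad
a_t=\operatorname{diag}(e^{t_1},\dots,e^{t_d}),\quad t\in E.
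\]

By Minkowski's theorem on linear forms, the box $\prod_i[-x_i,x_i]$ contains a
nonzero point of $L$ as soon as $x_1\cdots x_d\ge1$. Mordell \cite{Mo} asked how
far from sharp this theorem can be for a given lattice. The relevant quantities
are
\[
\kappa(L):=\sup\Bigl\{x_1\cdots x_d\colon\ x_i>0,\ \
L\cap\prod_{i=1}^d[-x_i,x_i]=\{0\}\Bigr\}
\]
and the \emph{Mordell constant} $\kappa_d:=\inf_L\kappa(L)$. Clearly,
\begin{equation}\label{inv}
\kappa(a_tL)=\kappa(L),\qquad \kappa(L\oplus L')=\kappa(L)\kappa(L').
\end{equation}
One has $\kappa_1=1$ and, by a theorem of Szekeres \cite{Sz},
$\kappa_2=(5+\sqrt5)/10$. Hence $\kappa_d$ decays at least exponentially. In the
other direction, Shapira and Weiss obtained the following bound.

\begin{thmA}[\cite{SW}]
For all $d\ge2$, one has $\kappa_d\ge d^{-d/2}$.
\end{thmA}

As far as we know, this order of decay has not been improved, so that
$\log(1/\kappa_d)$ was only known to lie between constant multiples of $d$ and
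$d\log d$. Our main result closes this gap.

\begin{thm}\label{thm-main}
For all $d\ge1$,
\[
\gamma^d\le\kappa_d\le\Bigl(\frac{5+\sqrt5}{10}\Bigr)^{\lfloor d/2\rfloor},
\qquad \gamma:=\bigl(4e\,\Gamma(1/4)^4\bigr)^{-1/3}=0.0810\cdots.
\]
\end{thm}

Thus, for every system of real linear forms, Minkowski's theorem is sharp up to
a dilation of the box by an absolute constant.

\begin{cor}\label{cor-lim}
The limit $\lim_{d\to\infty}\kappa_d^{1/d}$ exists and lies in $[0.081,0.851]$.
\end{cor}

We do not determine the value of this limit. The lower bound in
Theorem~\ref{thm-main} exceeds that of Theorem~A for $d\ge153$.

We deduce Theorem~\ref{thm-main} from a result on coverings. For a convex body
$K\subset\R^d$, not necessarily symmetric, let
\[
\mu(K,L):=\min\{\rho>0\colon \rho K+L=\R^d\}
\]
be the covering radius. Then $\mu(K,L)^d|K|$ is the density of the corresponding
covering. Let $\Delta=\{x\in\R_+^d\colon x_1+\dots+x_d\le1\}$.

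\begin{thm}\label{thm-cov}
For every convex body $K\subset\R^d$ and every unimodular lattice $L$,
\begin{equation}\label{cov}
\inf_{t\in E}\ \mu(K,a_tL)^d\,|K|\le\frac{d^d}{d!}.
\end{equation}
Equality holds for $K=\Delta$ and $L=\Z^d$.
\end{thm}

The plan of the proof resembles that of the study of Nikolskii constants by Dai,
Gorbachev and Tikhonov \cite[Section~4]{DGT}. There an extremal problem at a
single point, posed in an invariant space of polynomials or entire functions, is
paired with a dual problem. The first variation at a symmetric extremal element
produces the dual extremal element, and estimates follow by testing explicit
competitors. We apply a similar scheme to trigonometric polynomials with spectrum in
a large dilate of $K$, with orders of vanishing at a point in place of values.
The dual extremal element is then a singular weight, and the symmetries of the
extremal element single out a sublattice of $a_tL$. If this sublattice is the
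whole lattice, the weight yields a covering. A topological argument shows that
this happens for some $t$. The tools that implement the scheme differ from those
of \cite{DGT}, and their sources are given in Section~\ref{sec-hist}.

Section~\ref{sec-prel} collects the facts we need on valuations and weighted
$L^2$ spaces. The duality formula and the properties of the extremal valuations
are established in Section~\ref{sec-dual}. Theorem~\ref{thm-cov} is proved in
Section~\ref{sec-cov}, and Theorem~\ref{thm-main} and its corollary in
Section~\ref{sec-main}. Section~\ref{sec-app} contains applications.

\section{Historical background}\label{sec-hist}

That $\kappa_d>0$ for every $d$ was shown by Siegel, and another proof was given
by Davenport \cite{Da}. Hlawka \cite{Hl} obtained an explicit bound of the type
$\exp(-Cd^2)$. For the three-dimensional problem see Ramharter \cite{Ra}, and
for an account of the older literature see \cite{GL}. Theorem~A confirmed
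Ramharter's conjecture that $\limsup_d\kappa_d^{1/(d\log d)}>0$.

The use of covering dimension to find a good lattice in a diagonal orbit is due
to McMullen \cite{Mc}. Shapira and Weiss \cite{SW} showed by this method that
every orbit closure contains a stable lattice, that is, one whose sublattices
all have covolume at least $1$. Solan \cite{So} proved the same for the orbit
itself. A stable lattice has no nonzero point in the open unit ball, and the
inscribed cube gives Theorem~A. Our Lemma~\ref{lem-top} is a form of Solan's
topological argument. For covering radii under stability assumptions, see
\cite{RS,LRR} and the end of Section~\ref{sec-main}.

The functional minimized in Section~\ref{sec-dual} is a finite-dimensional
version of one from the theory of K\"ahler--Ricci solitons \cite{HL,BLXZ}. The
idea of deriving convexity and uniqueness from the summation formula for
multiplier ideals belongs to Xu and Zhuang \cite{XZ}. The idea of using a
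minimizer of such a functional to produce an isolated singularity comes from the
recent work on Fujita's freeness conjecture \cite{OAI}. We use no theorem from
these four papers. Finally, the exchange argument in Lemma~\ref{lem-box} is a
continuous analogue of Gomory's argument for irreducible points of corner
polyhedra \cite{Go}.

\section{Preliminaries}\label{sec-prel}

Let $T=(\CC\setminus\{0\})^d$, $\one=(1,\dots,1)$, and
$\cR=\CC[z_1^{\pm1},\dots,z_d^{\pm1}]$. For a finite nonempty $S\subset\Z^d$,
let $\Pi_S$ be the span of the monomials $z^b$, $b\in S$. This is the space of
trigonometric polynomials with spectrum in $S$. It is invariant under the
translations $f\mapsto f(\zeta\,\cdot)$, $\zeta\in T$.

First, we recall quasi-monomial valuations; see \cite[Sections~3--5]{JM}. Let
$\pi\colon Y\to T$ be a proper birational morphism with $Y$ smooth. Let
$D_1,\dots,D_r$ be components of a simple normal crossing divisor on $Y$, with
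local equations $y_i$ at the generic point of a component of $\bigcap_i D_i$,
and let $\lambda\in\R_+^r$. Expanding $f\circ\pi=\sum_\beta c_\beta y^\beta$ at
that point, one sets
\[
v(f)=\min\{\lambda\cdot\beta\colon c_\beta\ne0\},\qquad
A(v)=\sum_i\lambda_i(1+\ord_{D_i}\operatorname{Jac}\pi).
\]
The log discrepancy $A(v)$ depends only on the valuation $v$, and is positive
unless $v$ is the trivial valuation $0$. We have $v\ge0$ on $\cR$ and
$v(z^b)=0$. The centre $\cen(v)\subset T$ is the zero set of the prime ideal
$\{f\in\cR\colon v(f)>0\}$. Denote by $\cV=\cV(T)$ the set of all such
valuations with $\one\in\cen(v)$. It contains $0$, and also the order of
vanishing $\ord$ at $\one$, for which $A(\ord)=d$.

For a nonzero ideal $\mathfrak a=(g_1,\dots,g_l)$ put
$|\mathfrak a|^2=\sum_i|g_i|^2$ and $v(\mathfrak a)=\min_i v(g_i)$. We use three
known facts.

\begin{enumerate}[(V1)]
\item For nonzero $f_1,\dots,f_N\in\cR$, the following set is closed:
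\[
\{(\alpha,u)\in\R_+^N\times\R\colon\ \exists\,v\in\cV,\ \
v(f_j)\ge\alpha_j\ \forall j,\ \ A(v)\le u\}.
\]
Indeed, retraction to a fixed log resolution of $f_1\cdots f_N$ preserves the
values $v(f_j)$, does not increase $A(v)$, and can only enlarge the centre
\cite{JM}. So this set is a finite union of polyhedral cones.

\item For $p_j\ge0$, the function $\prod_j|\mathfrak a_j|^{-2p_j}$ is integrable
near $\one$ if and only if $\sum_jp_jv(\mathfrak a_j)<A(v)$ for all
$v\in\cV\setminus\{0\}$. This is the usual criterion on a log resolution
\cite[Section~9.3]{La}, combined with the same retraction.

\item If $(\sum_j|g_j|^2)^{-c}$ is integrable near $\one$, where
$g_j\in\cR\setminus\{0\}$ and $c>0$, then so is $\prod_j|g_j|^{-2c_j}$ for some
$c_j\ge0$ with $\sum_jc_j=c$. This is the formula
\[
\mathcal J\bigl((\mathfrak a_1+\dots+\mathfrak a_l)^c\bigr)=
\sum_{c_1+\dots+c_l=c}\mathcal J(\mathfrak a_1^{c_1}\cdots\mathfrak a_l^{c_l})
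\]
for multiplier ideals (\cite{Ta}, \cite[Corollary~2]{JoM}), read in the local
ring at $\one$.
\end{enumerate}

Second, we need some linear algebra. A basis $\{f_j\}$ of a subspace of $\Pi_S$
is \emph{adapted} to $v$ if $v(\sum_j c_jf_j)=\min\{v(f_j)\colon c_j\ne0\}$
for all coefficients $c_j$. The subspaces $\{f\in\Pi_S\colon v(f)\ge u\}$ form a
flag. Hence an adapted basis of a subspace extends to an adapted basis of
$\Pi_S$, and any two valuations have a common adapted basis. Define
\[
Z(v,S):=\min\Bigl\{\sum_je^{-v(f_j)}\colon\ \{f_j\}\text{ is a basis of }\Pi_S\Bigr\}.
\]
The minimum is attained at every adapted basis, because such a basis has the
largest possible number of elements in each member of the flag. Since $\Pi_S$
contains a monomial, $\min_jv(f_j)=0$ for every basis. It follows that
\begin{equation}\label{Z1}
1\le Z(v,S)\le\#S,\qquad Z(v,S+b)=Z(v,S),\quad b\in\Z^d.
\end{equation}
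Moreover, $Z(v,S)$ increases with $S$, and a union of bases of the spaces
$\Pi_{S_i}$ contains a basis of their sum. Therefore
\begin{equation}\label{Z2}
Z(v,S)\le\sum_iZ(v,S_i)\quad\text{if } S\subset\bigcup_iS_i.
\end{equation}

Finally, we explain how a singular weight produces a covering. Let $h_Q$ be the
support function of a compact convex set $Q\subset\R^d$, and write
$\operatorname{Log}z=(\log|z_1|,\dots,\log|z_d|)$. The proof of the next lemma
is the standard H\"ormander--Bombieri construction.

\begin{lem}\label{lem-hor}
Let $\varphi$ be plurisubharmonic on $T$, with
$\varphi(z)\le h_Q(\operatorname{Log}z)+O(1)$. Suppose that $e^{-2\varphi}$ is
locally integrable in $U\setminus\{\one\}$ for some neighbourhood $U$ of $\one$,
but is not integrable near $\one$. Then $Q+\Z^d=\R^d$.
\end{lem}

\begin{proof}
Fix $x\in\R^d$ and $\eta>0$, and put
\[
\psi(z)=2\varphi(z)-2x\cdot\operatorname{Log}z+2\eta\sum_i\log(|z_i|+|z_i|^{-1}).
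\]
The last sum is smooth and strictly plurisubharmonic, so
$i\partial\bar\partial\psi$ dominates a K\"ahler form on the Stein manifold $T$.
Under this condition every $\bar\partial$-closed $(d,1)$-form in
$L^2(e^{-\psi})$ is $\bar\partial$ of a $(d,0)$-form in $L^2(e^{-\psi})$
\cite[Chapter~5]{De}. Take $\chi\in C_c^\infty(U)$ equal to $1$ near $\one$, and
apply this to $\bar\partial\chi\wedge\bigwedge_i dz_i/z_i$. We obtain a function
$u$ with $\bar\partial u=\bar\partial\chi$ and
$\int_T|u|^2e^{-\psi}\,d\omega<\infty$, where $\omega$ is the Haar measure. Near
$\one$ the function $u$ is holomorphic and $e^{-\psi}$ is not integrable, so
$u(\one)=0$. Thus $f=\chi-u$ is holomorphic on $T$ and $f(\one)=1$.

Let $Q'=Q-x+\eta[-1,1]^d$. Since $\psi\le2h_{Q'}(\operatorname{Log}z)+O(1)$, we
have $\int_T|f|^2e^{-2h_{Q'}(\operatorname{Log}z)}\,d\omega<\infty$. If $z^b$
occurs in the Laurent series of $f$, then Parseval's identity gives
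$\int_{\R^d}e^{2b\cdot y-2h_{Q'}(y)}\,dy<\infty$, which forces $b\in Q'$.
Letting $\eta\to0$, we find an integer point in $Q-x$.
\end{proof}

\section{A duality formula and characterization of the extremal valuations}
\label{sec-dual}

Let $\mathbf f=(f_1,\dots,f_N)$ consist of nonzero elements of $\cR$. Denote by
$P(\mathbf f)$ the set of $p\in\R_+^N$ for which the weight
$W_p=\prod_j|f_j|^{-2p_j}$ is integrable near $\one$. Equivalently, the weighted
Nikolskii constant
\[
\sup\Bigl\{|f(\one)|\colon\ f\in\cR,\ \int_U|f|^2W_p\,d\omega\le1\Bigr\}
\]
is nonzero for a small ball $U$ centred at $\one$.

\begin{thm}\label{thm-dual}
For every $\alpha\in\R_+^N$,
\begin{equation}\label{dual}
\sup_{p\in P(\mathbf f)}p\cdot\alpha=
\min\{A(v)\colon\ v\in\cV,\ v(f_j)\ge\alpha_j\ \text{for all }j\},
\end{equation}
where $\min\emptyset=\infty$.
\end{thm}

The left side of \eqref{dual} is subadditive in $\alpha$. This gives the
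following substitute for the sum of two valuations.

\begin{cor}\label{cor-sum}
Given $v,w\in\cV$ and finitely many nonzero $f_j\in\cR$, there is $u\in\cV$ with
$A(u)\le A(v)+A(w)$ and $u(f_j)\ge v(f_j)+w(f_j)$ for all $j$.
\end{cor}

We now state our extremal problem. Fix $m>0$, a finite family of finite nonempty
sets $S\subset\Z^d$, and weights $c_S>0$ with $\sum_Sc_S=1$. Put
\begin{equation}\label{F}
F(v):=mA(v)+\sum_Sc_S\log Z(v,S),\qquad F_*:=\inf_{v\in\cV}F(v),
\end{equation}
and
\[
\dist_S(v,w):=\sup_{0\ne f\in\Pi_S}\bigl|e^{-v(f)}-e^{-w(f)}\bigr|.
\]

One more construction is needed. Suppose that $T=T'\times T''$, with coordinates
$(z',z'')$ and $\dim T''=k<d$. Let $v'\in\cV(T')$ and $\va\ge0$. Using the
Taylor expansion $f=\sum_{\beta}g_\beta(z')(z''-\one)^\beta$ of $f\in\cR$, set
\begin{equation}\label{veps}
v_\va(f):=\min_\beta\bigl(v'(g_\beta)+\va|\beta|\bigr).
\end{equation}
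If $v'$ is monomial on a model $Y'$, then $v_\va$ is monomial on $Y'\times T''$,
with weight $\va$ on each divisor $\{z''_i=1\}$. Hence $v_\va\in\cV$ and
$A(v_\va)=A(v')+k\va$. Also $\cen(v_0)=\cen(v')\times T''$.

\begin{thm}\label{thm-ext}
Problem \eqref{F} has the following properties.
\begin{enumerate}[\rm(i)]
\item A minimizer $v_*\in\cV$ exists. For all $v,w\in\cV$ and all $S$ in the
family,
\begin{equation}\label{stab}
c_S\dist_S(v,w)^2\le16(\#S)^2\bigl(F(v)+F(w)-2F_*\bigr).
\end{equation}
In particular, all minimizers coincide on each $\Pi_S$.

\item Let $\{f_{S,j}\}_j$ be a basis of $\Pi_S$ adapted to a minimizer $v_*$,
and let $p_{S,j}=c_Se^{-v_*(f_{S,j})}/Z(v_*,S)$. Then
\begin{equation}\label{char}
\sum_{S,j}p_{S,j}\,w(f_{S,j})\le mA(w)\quad\text{for all }w\in\cV,
\end{equation}
with equality for $w=v_*$.

\item Let $H$ be the identity component of the algebraic group
\[
G=\{\zeta\in T\colon\ v_*(f(\zeta\,\cdot))=v_*(f)\ \text{for all $S$ and all }f\in\Pi_S\}.
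\]
The centre of every minimizer lies in $H$. If $H=T$, then $0$ is a minimizer.
If $H\ne T$, choose monomial coordinates in which $T=T'\times T''$ and
$H=\{\one\}\times T''$. Then there is a minimizer $v_0$ of the form
\eqref{veps}, with $\va=0$ and $\cen(v')=\{\one\}$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{thm-dual}}
Denote the left side of \eqref{dual} by $h(\alpha)$. By (V2), $h(\alpha)\le A(v)$
for every $v$ admitted on the right. It remains to find such a $v$ with
$A(v)\le h(\alpha)$ when $h(\alpha)<\infty$. For $\alpha=0$ take $v=0$.

Let $\alpha\ne0$ be rational. Choose $q>0$ such that $q/\alpha_j$ is an integer
whenever $\alpha_j>0$, and let $\mathfrak a$ be generated by the corresponding
powers $f_j^{q/\alpha_j}$. Take $c>h(\alpha)/q$. If $|\mathfrak a|^{-2c}$ were
integrable near $\one$, then (V3) would give $p\in P(\mathbf f)$ with
$p\cdot\alpha=qc>h(\alpha)$, which is impossible. By (V2), there is
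$v\in\cV$ with $c\,v(\mathfrak a)\ge A(v)>0$. Rescale it so that
$v(\mathfrak a)=q$. Then $v(f_j)\ge\alpha_j$ for all $j$, and $A(v)\le qc$.
Now let $qc\to h(\alpha)$ and apply (V1).

A general $\alpha$ is a limit of rational vectors $\alpha'\in\R_+^N$ with
$\alpha'_j\le\alpha_j$. Since $h(\alpha')\le h(\alpha)$, another application of
(V1) finishes the proof.

\subsection{Proof of Theorem \ref{thm-ext}}
(i) We begin with \eqref{stab}. In each $\Pi_S$ take a basis $\{f_j\}$ adapted
to both $v$ and $w$, and consider the probability vectors
$p_j=e^{-v(f_j)}/Z(v,S)$ and $q_j=e^{-w(f_j)}/Z(w,S)$. Apply
Corollary~\ref{cor-sum} to $v/2$, $w/2$ and the union of these bases. The
resulting $u$ satisfies
\[
F_*\le F(u)\le\frac{F(v)+F(w)}2+\sum_Sc_S\log\sum_j\sqrt{p_jq_j}.
\]
Since $\sum_j\sqrt{p_jq_j}=1-\frac12\sum_j(\sqrt{p_j}-\sqrt{q_j})^2$, we get
\[
\sum_Sc_S\sum_j(\sqrt{p_j}-\sqrt{q_j})^2\le F(v)+F(w)-2F_*.
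\]
Next, $e^{-v(f_j)}=p_j/\max_ip_i$ and $\max_ip_i\ge1/\#S$, and similarly for
$w$. As the basis is adapted to both valuations,
\begin{align*}
\dist_S(v,w)&=\max_j\bigl|e^{-v(f_j)}-e^{-w(f_j)}\bigr|\\
&\le2\,\#S\,\max_j|p_j-q_j|\le4\,\#S\,\max_j|\sqrt{p_j}-\sqrt{q_j}|.
\end{align*}
This proves \eqref{stab}.

Let $\{v_n\}$ be a minimizing sequence. By \eqref{Z1}, the numbers $A(v_n)$ are
bounded. For $f\ne0$, a small negative power of $|f|$ is integrable near $\one$,
so $v_n(f)$ is bounded by (V2). By \eqref{stab}, $e^{-v_n}$ converges uniformly
on each $\Pi_S\setminus\{0\}$, and the limit is $e^{-\alpha}$ for a finite
function $\alpha$. This function is invariant under nonzero scalars and satisfies
$\alpha(f+g)\ge\min\{\alpha(f),\alpha(g)\}$. Hence it has adapted bases
$\{f_{S,j}\}$, and uniform convergence gives
$Z(v_n,S)\to\sum_je^{-\alpha(f_{S,j})}$. Consequently $A(v_n)$ converges. By
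(V1), there is $v_*\in\cV$ with $v_*(f_{S,j})\ge\alpha(f_{S,j})$ and
$A(v_*)\le\lim A(v_n)$. Then $F(v_*)\le F_*$.

(ii) Corollary~\ref{cor-sum}, applied to $v_*$ and $\va w$, gives
\[
F_*\le mA(v_*)+\va mA(w)+\sum_Sc_S\log\sum_je^{-v_*(f_{S,j})-\va w(f_{S,j})},
\qquad\va\ge0.
\]
This is an equality at $\va=0$, and the derivative there yields \eqref{char}.
The equality for $w=v_*$ holds because the smooth function $s\mapsto F(sv_*)$
has a minimum at $s=1$.

(iii) The group $G$ is the stabilizer of finitely many subspaces, so it is
algebraic and $H$ is a subtorus. By (i), it does not depend on the minimizer.
Let $v$ be a minimizer and $\zeta\in\cen(v)$. The valuation
$f\mapsto v(f(\zeta^{-1}\cdot))$ has centre $\zeta^{-1}\cen(v)$, which contains
$\one$. So it belongs to $\cV$, and it has the same value of $F$ as $v$. By
(i), $\zeta\in G$. Since $\cen(v)$ is irreducible and contains $\one$, it lies
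in $H$.

The flags defined by $v_*$ are $H$-invariant, so there are adapted bases
$\{f_{S,j}\}$ consisting of eigenvectors of $H$. If $H=T$, these are monomials.
Then $Z(v_*,S)=\#S$, and $F(0)\le F(v_*)$.

If $H\ne T$, each $f_{S,j}$ is the product of a monomial in $z''$ and a Laurent
polynomial $g_{S,j}(z')$. By Fubini's theorem, $P(\mathbf f)=P(\mathbf g)$,
where the second set is formed on $T'$. Apply Theorem~\ref{thm-dual} on $T$ and
on $T'$ with $\alpha_{S,j}=v_*(f_{S,j})$. We obtain $v'\in\cV(T')$ with
$v'(g_{S,j})\ge v_*(f_{S,j})$ and $A(v')\le A(v_*)$. The associated valuation
$v_0$ satisfies $F(v_0)\le F(v_*)$, so it is a minimizer. Its centre
$\cen(v')\times T''$ therefore lies in $H$, which means that
$\cen(v')=\{\one\}$.

\section{Proof of Theorem \ref{thm-cov}}\label{sec-cov}

After a translation we may assume that $0$ is an interior point of $K$. Write
$\|\cdot\|_K$ for the gauge of $K$, and $\mu_*=\inf_{t\in E}\mu(K,a_tL)$. The
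main work is to prove, in every dimension, the slightly weaker estimate
\begin{equation}\label{weak}
\mu_*\le(d+1)\,(d!\,|K|)^{-1/d}.
\end{equation}

Let us first derive the theorem from \eqref{weak}. Consider the body
\[
K_N=\Bigl\{(x^1,\dots,x^N)\in\R^{dN}\colon\ \sum_j\|x^j\|_K\le1\Bigr\}.
\]
Since $d!\,|K|=\int e^{-\|x\|_K}\,dx$, we have $(dN)!\,|K_N|=(d!\,|K|)^N$. Every
lattice in the diagonal orbit of $L^{\oplus N}$ has the form
$\bigoplus_js_ja_{t^j}L$, with $t^j\in E$, $s_j>0$ and $\prod_js_j=1$. The
formula $\mu(K,L)=\max_x\min_{\lambda\in L}\|x-\lambda\|_K$ shows that its
covering radius for $K_N$ equals $\sum_js_j\mu(K,a_{t^j}L)$, which is at least
$N\mu_*$. Thus \eqref{weak} in dimension $dN$ gives
\[
N\mu_*\le(dN+1)(d!\,|K|)^{-1/d},
\]
and \eqref{cov} follows as $N\to\infty$. For the case of equality, note that
every point of $\R_+^d$ congruent to $(1-\va)(e^{t_1},\dots,e^{t_d})$ modulo
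$a_t\Z^d$, where $0<\va<1$, has coordinate sum at least
$(1-\va)\sum_ie^{t_i}\ge(1-\va)d$. Hence $\mu(\Delta,a_t\Z^d)\ge d$ for all
$t\in E$.

We turn to \eqref{weak}. By homogeneity, it suffices to assume that
\begin{equation}\label{vol}
d!\,|K|>(d+1)^d
\end{equation}
and to find, for each $m_0\ge1$, a point $t\in E$ with
$\mu(K,a_tL)\le1+1/m_0$.

Write $L=M\Z^d$ and $M_t=a_tM$. Let $B_r$ be the closed Euclidean ball of radius
$r$ about $0$, and fix radii with $B_{r_1}\subset K\subset B_{r_2}$. Put
\[
S(t,s)=\{b\in\Z^d\colon M_tb\in sK\}.
\]
Then $\#S(t,s)=(|K|+o(1))s^d$ as $s\to\infty$, locally uniformly in $t$. For a
continuous function $m=m(t)\ge m_0$, consider
\[
F_t(v)=mA(v)+\int_m^{m+1}\log Z(v,S(t,s))\,ds.
\]
This is a functional of the form \eqref{F}. In Steps 2 and 3 we shall need $m$
to be large. This will mean that $m(t)$ exceeds a locally bounded function of
$t$ determined by $K$ and $L$, so a continuous choice of $m(t)$ is possible.

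Let $H(t)$ be the subtorus attached to $F_t$ by Theorem~\ref{thm-ext}(iii), and
let
\[
\Lambda(t)=\{b\in\Z^d\colon\ \zeta^b=1\text{ for all }\zeta\in H(t)\}.
\]
This is a primitive sublattice of $\Z^d$ of rank $d-\dim H(t)$.

\medskip
\emph{Step 1. If $\Lambda(t)=\Z^d$, then $\mu(K,a_tL)\le1+1/m$.}

Here $H(t)=\{\one\}$, so a minimizer $v_*$ has centre $\{\one\}$. Thus
$v_*(\mathfrak m)>0$ for $\mathfrak m=(z_1-1,\dots,z_d-1)$. Given $\eta>0$,
choose $\delta\in(0,1)$ with $\delta A(v_*)\le\eta\,v_*(\mathfrak m)$. In the
notation of Theorem~\ref{thm-ext}(ii), put
\[
\varphi_0=\frac{1-\delta}m\sum_{S,j}p_{S,j}\log|f_{S,j}|,\qquad
\varphi=\varphi_0+\eta\log|\mathfrak m|.
\]
By \eqref{char} and (V2), $e^{-2\varphi_0}$ is integrable near $\one$. Hence
$e^{-2\varphi}$ is locally integrable in a punctured neighbourhood of $\one$. On
the other hand, the equality in \eqref{char} gives
\[
\frac{1-\delta}m\sum_{S,j}p_{S,j}v_*(f_{S,j})+\eta\,v_*(\mathfrak m)\ge A(v_*),
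\]
so $e^{-2\varphi}$ is not integrable near $\one$. All the spectra $S$ lie in
$(m+1)M_t^{-1}K$, and $\sum p_{S,j}=1$. Therefore Lemma~\ref{lem-hor} applies
with $Q=(1+1/m)M_t^{-1}K+\eta[-1,1]^d$. It remains to let $\eta\to0$.

\medskip
\emph{Step 2. If $m$ is large, then $\Lambda(t)\ne\{0\}$.}

Otherwise $H(t)=T$, and $0$ is a minimizer. Every basis is adapted to $0$, so we
may use \eqref{char} with $w=\ord$ and with bases adapted to $\ord$. It follows
that for some $S\supset S(t,m)$ the mean order of the elements of such a basis
is at most $dm$. The basis elements of order at most $u$ have linearly
independent $u$-jets at $\one$, so there are at most
$\binom{u+d}d\le(u+d)^d/d!$ of them. Hence the $j$th smallest order is at least
$(d!\,j)^{1/d}-d$, and the mean order is at least
\[
\frac d{d+1}(d!\,\#S)^{1/d}-d\ge
\Bigl(\frac{(d!\,|K|)^{1/d}}{d+1}+o(1)\Bigr)dm.
\]
By \eqref{vol}, this exceeds $dm$ for large $m$, a contradiction.

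\medskip
\emph{Step 3. There is $C=C(K)$, independent of $t$, such that if $m$ is large
and $0<\rank\Lambda(t)<d$, then $\det(M_t\Lambda(t))\le C$.}

Here $\det$ denotes the covolume of a lattice in its span. Put
$n=\rank\Lambda(t)$, $k=d-n$, and $S'=S(t,m/2)$. Each $S$ occurring in $F_t$
contains $S'+S'$. Also $M_tS\subset B_{2mr_2}$, so a maximal subset of $M_tS$
with mutual distances greater than $mr_1/2$ has at most $C_0=(1+8r_2/r_1)^d$
points. Thus $S$ is covered by at most $C_0$ integer translates of $S'$. By
\eqref{Z1} and \eqref{Z2},
\begin{equation}\label{doubling}
Z(v,S)\le C_0Z(v,S'),\qquad v\in\cV.
\end{equation}

Let $D$ be the number of classes modulo $\Lambda(t)$ that meet $S'$. The
restrictions of the elements of $\Pi_{S'}$ to $H(t)$ form a space of dimension
$D$. Choose $h\in\Pi_{S'}$ whose restriction is nonzero and vanishes at $\one$
to the largest possible order $\nu$. The $\nu$-jet at $\one$ is injective on the
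space of restrictions, so $D\le(\nu+1)^k$.

Let $v_0$ be the minimizer from Theorem~\ref{thm-ext}(iii), and let $v_\va$ be
given by \eqref{veps}. In the expansion of $h$, the coefficients $g_\beta$ with
$|\beta|<\nu$ vanish at $\one$, while some coefficient does not. Since
$\cen(v')=\{\one\}$, we have $v_0(h)=0$ and $v_\va(h)\ge\va\nu$ for small
$\va>0$. Multiply a $v_0$-adapted basis of $\Pi_{S'}$ by $h$, and extend the
result to a $v_0$-adapted basis of $\Pi_S$. Testing $v_\va\ge v_0$ on this basis
and using \eqref{doubling}, we get
\[
Z(v_\va,S)\le Z(v_0,S)-(1-e^{-\va\nu})Z(v_0,S')
\le Z(v_0,S)\Bigl(1-\frac{1-e^{-\va\nu}}{C_0}\Bigr).
\]
Therefore
\[
0\le F_t(v_\va)-F_t(v_0)\le mk\va-\frac{1-e^{-\va\nu}}{C_0}.
\]
Letting $\va\to0$ gives $\nu\le C_0km$, and so $D\le(2C_0dm)^k$.

For large $m$ we have $\#S'\ge2^{-d-1}|K|m^d$. Hence some class modulo
$\Lambda(t)$ contains at least $cm^n$ points of $S'$, where $c=c(K)>0$.
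Subtracting one of them, we find at least $cm^n$ points of $M_t\Lambda(t)$ in
$B_{mr_2}$. A subspace of dimension $n-1$ contains at most
$(1+2mr_2/\ell(t))^{n-1}$ points of $a_tL\cap B_{mr_2}$, where $\ell(t)$ is the
length of a shortest nonzero vector of $a_tL$. So for large $m$ our points span
an $n$-dimensional space. Then $M_t\Lambda(t)$ has a fundamental domain in its
span contained in $B_{nmr_2}$. The translates of this domain by our points are
disjoint and lie in $B_{(n+1)mr_2}$. Consequently
\[
cm^n\det(M_t\Lambda(t))\le(2(n+1)mr_2)^n,
\]
which is the required bound.

\medskip
\emph{Step 4. For each $t$, one has $\Lambda(\tau)\supset\Lambda(t)$ for all
$\tau$ near $t$.}

The weight $c_S(t)$ of a set $S$ in $F_t$ is the length of
\[
[m(t),m(t)+1]\cap
\bigl[\max_{b\in S}\|M_tb\|_K,\ \min_{b\notin S}\|M_tb\|_K\bigr).
\]
It is continuous in $t$, and locally only finitely many $S$ occur. Let $w_\tau$
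be a minimizer of $F_\tau$. Then $A(w_\tau)\le F_\tau(0)$ is locally bounded.
Together with \eqref{Z1}, this gives, as $\tau\to t$,
\[
F_t(w_\tau)=F_\tau(w_\tau)+o(1)\le F_\tau(w_t)+o(1)=F_t(w_t)+o(1).
\]
By \eqref{stab}, $\dist_S(w_\tau,w_t)\to0$ for every $S$ with $c_S(t)>0$. For
such $S$ we also have $c_S(\tau)>0$ when $\tau$ is near $t$. Hence, for
$\zeta\in H(\tau)$ and $0\ne f\in\Pi_S$,
\[
\bigl|e^{-w_t(f(\zeta\,\cdot))}-e^{-w_t(f)}\bigr|\le2\dist_S(w_\tau,w_t).
\]
Since $w_t$ takes finitely many values on $\Pi_S$, the left side vanishes for
all these $\zeta$ and $f$ once $\tau$ is close enough to $t$. As $H(\tau)$ is
connected, we conclude that $H(\tau)\subset H(t)$, which proves Step~4.

\medskip
The last ingredient is the following lemma, whose proof is postponed to the next
subsection.

\begin{lem}\label{lem-top}
There is no map $t\mapsto\Lambda(t)$ from $E$ to the primitive sublattices of
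$\Z^d$ other than $\{0\}$ and $\Z^d$ such that $\det(M_t\Lambda(t))$ is bounded
on $E$ and, for each $t$, $\Lambda(\tau)\supset\Lambda(t)$ for all $\tau$ near
$t$.
\end{lem}

By this lemma and Steps 2--4, there is $t\in E$ with $\Lambda(t)=\Z^d$. Step~1
then gives $\mu(K,a_tL)\le1+1/m_0$. This proves \eqref{weak} and the theorem.

\subsection{Proof of Lemma \ref{lem-top}}
For $d=1$ there is nothing to prove. Let $d\ge2$, and suppose that such a map
exists, with bound $C$. For each $t$ choose $r(t)\in(0,1]$ so that
$\Lambda(\tau)\supset\Lambda(t)$ whenever $|\tau-t|<2r(t)$. The open sets
\[
U_\Lambda=\bigcup_{t\colon\Lambda(t)=\Lambda}\{\tau\in E\colon|\tau-t|<r(t)\}
\]
cover $E$. If the balls about $t$ and $t'$ meet and $r(t)\ge r(t')$, then
$\Lambda(t')\supset\Lambda(t)$. Hence the sublattices $\Lambda$ for which
$U_\Lambda$ contains a given point form a chain.

Let $\xi_I(\Lambda)$, where $I\subset\{1,\dots,d\}$ and $\#I=\rank\Lambda$, be
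the maximal minors of a basis of $M\Lambda$. By the Cauchy--Binet formula,
\begin{equation}\label{CB}
\det(M_t\Lambda)^2=\sum_I\xi_I(\Lambda)^2\exp\Bigl(2\sum_{i\in I}t_i\Bigr).
\end{equation}
Thus $G_\Lambda=\{t\in E\colon\det(M_t\Lambda)\le e^dC\}$ is a closed convex set
containing $U_\Lambda$. The family $\{G_\Lambda\}$ is locally finite, because
$\Z^d$ has finitely many primitive sublattices of bounded covolume.

For a chain
$\sigma=(\{0\}\ne\Lambda_1\subsetneq\dots\subsetneq\Lambda_l\ne\Z^d)$ of
primitive sublattices put $G_\sigma=\bigcap_jG_{\Lambda_j}$. Coordinates that
are linearly independent on a subspace remain so on any larger subspace. So
there are sets
$\emptyset\ne I_1\subsetneq\dots\subsetneq I_l\subsetneq\{1,\dots,d\}$ with
$\xi_{I_j}(\Lambda_j)\ne0$. If $G_\sigma$ contains a line with direction
$u\in E$, then \eqref{CB} forces $\sum_{i\in I_j}u_i=0$ for every $j$. These
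are $l$ independent conditions on $E$. Hence $G_\sigma$, if nonempty, is the
product of a linear space of dimension at most $d-1-l$ and a closed convex set
containing no line. The latter is homeomorphic to a closed ball, possibly a
point, or to a closed half-space \cite{Kl}. For real cohomology with compact
supports, this gives
\begin{equation}\label{Hc}
\mathrm H_c^q(G_\sigma)=0\quad\text{for }q\ge d-l.
\end{equation}

Let $X\subset E\times\ell^1$ consist of the pairs $(t,w)$ in which
$w=(w_\Lambda)$ is a probability vector whose support is a chain $\sigma$ with
$t\in G_\sigma$. By local finiteness, $X$ is locally compact and the projection
$X\to E$ is proper. Let $X_l$ be the closed subset on which the support of $w$
has at most $l$ elements, so that $X_0=\emptyset$ and $X_{d-1}=X$. The space
$X_l\setminus X_{l-1}$ is the topological disjoint union of the products
$G_\sigma\times\R^{l-1}$ over the chains of length $l$. By \eqref{Hc}, the first
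term vanishes in the exact sequence
\[
\mathrm H_c^{d-1}(X_l\setminus X_{l-1})\to\mathrm H_c^{d-1}(X_l)\to
\mathrm H_c^{d-1}(X_{l-1}).
\]
By induction, $\mathrm H_c^{d-1}(X)=0$.

On the other hand, a partition of unity subordinate to $\{U_\Lambda\}$ defines a
continuous section $E\to X$ of the projection, and this section is proper. So
the identity map of $\mathrm H_c^{d-1}(E)\cong\R$ factors through
$\mathrm H_c^{d-1}(X)=0$. This contradiction proves the lemma.

\section{Proofs of Theorem \ref{thm-main} and Corollary \ref{cor-lim}}
\label{sec-main}

The passage from coverings to empty boxes is elementary.

\begin{lem}\label{lem-box}
Let $L$ be unimodular and $\rho\Delta+L=\R^d$. Then, for $0<\theta<1$,
\[
\kappa(L)^{1-\theta}\ge\frac{\Gamma(\theta d+1)}{\rho^{\theta d}\,\Gamma(\theta)^d}.
\]
\end{lem}

\begin{proof}
Order $\R^d$ by the sum of the coordinates, breaking ties lexicographically.
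This is a translation-invariant total order $\prec$. Every coset of $L$ meets
$\rho\Delta$ in a finite nonempty set. Hence it has a least element in $\R_+^d$,
and this element lies in $\rho\Delta$. These least elements form the Borel set
\[
\Omega=\R_+^d\setminus\bigcup_{\lambda\in L,\ \lambda\succ0}(\R_+^d+\lambda).
\]
It is a fundamental domain for $L$, so $|\Omega|=1$.

Let $x\in\Omega$, and suppose that a nonzero $\lambda\in L$ satisfies
$|\lambda_i|\le x_i$ for all $i$. Then $x+\lambda$ and $x-\lambda$ both lie in
$\R_+^d$, and one of them precedes $x$, which is impossible. Thus
$x_1\cdots x_d\le\kappa(L)$ everywhere on $\Omega$. By Dirichlet's integral,
\[
1=|\Omega|\le\kappa(L)^{1-\theta}\int_{\rho\Delta}(x_1\cdots x_d)^{\theta-1}\,dx
=\kappa(L)^{1-\theta}\,\frac{\rho^{\theta d}\,\Gamma(\theta)^d}{\Gamma(\theta d+1)}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
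Let $L$ be unimodular and $\rho>d$. Since $|\Delta|=1/d!$,
Theorem~\ref{thm-cov} gives $t\in E$ with $\rho\Delta+a_tL=\R^d$. Apply
Lemma~\ref{lem-box} to $a_tL$, use \eqref{inv}, and let $\rho\to d$. As
$\Gamma(u+1)\ge(u/e)^u$ for $u>0$, we obtain
\[
\kappa(L)^{1-\theta}\ge\Bigl(\frac{(\theta/e)^\theta}{\Gamma(\theta)}\Bigr)^d.
\]
The choice $\theta=1/4$ gives $\kappa(L)\ge\gamma^d$. The upper bound follows
from \eqref{inv} and the values of $\kappa_1$ and $\kappa_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-lim}]
By \eqref{inv}, $\kappa_{d+d'}\le\kappa_d\kappa_{d'}$. So $\kappa_d^{1/d}$
converges to its infimum, which lies between $\gamma$ and
$\sqrt{\kappa_2}=0.8506\cdots$.
\end{proof}

The argument of Lemma~\ref{lem-box} also gives a second route to an exponential
bound, with an unspecified base. Choose in each coset the point $x$ of least
$\ell^1$-norm, breaking ties lexicographically. If $\lambda\in L$ and
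$|\lambda_i|\le|x_i|$ for all $i$, then
$\|x+\lambda\|_1+\|x-\lambda\|_1=2\|x\|_1$, and again $\lambda=0$. Hence the
lemma holds for the $\ell^1$-ball in place of $\Delta$, with an extra factor
$2^{-d}$ on the right. By \cite{RS} and the solution of the slicing problem
\cite{KL}, stable lattices have Euclidean covering radius $O(\sqrt d)$, and so
$\ell^1$ covering radius $O(d)$. Together with \cite{So}, this yields
$\kappa_d\ge c^d$ for some absolute $c>0$.

\section{Applications to number fields and sampling}\label{sec-app}

Let $\mathbb K$ be a totally real number field of degree $d$, with discriminant
$D_{\mathbb K}$ and embeddings $\sigma_1,\dots,\sigma_d$. These embeddings map a
nonzero fractional ideal $\mathfrak b$ onto a lattice in $\R^d$ of covolume
$V=N(\mathfrak b)\sqrt{D_{\mathbb K}}$.

\begin{cor}\label{cor-nf}
There are positive numbers $x_i$ and $y_i$ with
\[
x_1\cdots x_d\ge13^{-d}\,V,\qquad y_1\cdots y_d\le e^d\,V,
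\]
such that no nonzero $\xi\in\mathfrak b$ satisfies $|\sigma_i(\xi)|\le x_i$ for
all $i$, while every translate of the box $\prod_i[0,y_i]$ contains the image of
an element of $\mathfrak b$.
\end{cor}

\begin{proof}
Rescale the lattice to be unimodular. Apply Theorem~\ref{thm-main}, and
Theorem~\ref{thm-cov} with $K=[0,1]^d$, noting that $\gamma>1/13$ and
$d^d/d!<e^d$.
\end{proof}

This is an arithmetic counterpart of the existence of a line bundle of degree
$g-1$ with $h^0=h^1=0$ on a complex curve of genus $g$. The role of $g-1$ is
played by $\frac12\log D_{\mathbb K}$, and each of the two vanishing statements
holds with an error $O(d)$ in the degree. For the first statement, Theorem~A
gives the error $\frac12d\log d$. That is no better than the trivial bound from
$|N(\xi)|\ge N(\mathfrak b)$ when $D_{\mathbb K}^{1/d}\le d$.

Our second application concerns entire functions with a separate exponential type
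in each variable.

\begin{cor}
For every unimodular lattice $L$ there are $\tau_1,\dots,\tau_d>0$ with
$\tau_1\cdots\tau_d\ge(\pi/13)^d$ such that
\[
\sum_{\lambda\in L}|f(\lambda)|^2=\int_{\R^d}|f(x)|^2\,dx
\]
for all $f(x)=\int_Qg(\xi)e^{ix\cdot\xi}\,d\xi$, where
$Q=\prod_i[-\tau_i,\tau_i]$ and $g\in L^2(Q)$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm-main}, there is a box $\prod_i[-x_i,x_i]$ with
$x_1\cdots x_d\ge13^{-d}$ containing no nonzero point of the dual lattice $L^*$.
Put $\tau_i=\pi x_i$. The translates of $Q$ by $2\pi L^*$ are then disjoint, and
the identity is Parseval's formula on $\R^d/2\pi L^*$.
\end{proof}

\end{document}
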